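# On generating a simple algebraic group by elements of given conjugacy classes

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be an almost simple algebraic group, with Weyl group $W$, over an algebraically closed field $k$ of characteristic $p\ge0$ which is not algebraic over a finite field. Let $g_1,\dots,g_t$ ($t\ge2$) be noncentral elements of $G$, let $C_i$ be the conjugacy class of $g_i$ and let $\mathbf C=C_1\times\dots\times C_t$. We say that $\mathbf C$ *generates* $G$ if the entries of some $x\in\mathbf C$ generate a Zariski dense subgroup.

Gerhardt [Ge] determined when this happens for $SL_n$. Burness, Gerhardt and Guralnick [BGG2] treated symplectic and orthogonal groups when each $g_i$ has prime order modulo the centre. For exceptional groups they showed in [BGG1] that $t\ge5$ suffices, and Burness [Bu] settled the case where each $g_i$ has order $p$. Here we solve the problem for all $G$, all $p$ and all classes.

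The solution is in terms of Lusztig's strata. In [L1], an element $g\in G$ is assigned the irreducible $W$-module $E_g$ spanned, in the homology of the flag manifold, by the components of the fixed point variety of $g$. The fibres of $g\mapsto E_g$ are the *strata*. They are indexed by a finite set independent of $k$. We shall see that $E_g$ also controls the fixed points of $g$ on every partial flag manifold. This lets us treat semisimple, unipotent and mixed classes together, in good and bad characteristic.

For an irreducible representation $E$ of a Weyl group, let $b(E)$ be the least $j$ such that $E$ occurs in the $j$-th symmetric power of the reflection representation. For a set $J$ of simple reflections, generating $W_J\subset W$, let $b_J(E)$ be the minimum of $b(E')$ over the irreducible constituents $E'$ of $E|_{W_J}$. Let $u_J$ be the number of reflections of $W$ outside $W_J$.

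**0.2.** Isogenies do not affect the problem. In type $B_n$ ($n\ge2$) with $p\ne2$ we take $G=SO_{2n+1}$. In the remaining cases of type $B_n$ or $C_n$ ($n\ge2$) we take $G=Sp_{2n}$. Ranks and minimal polynomials then refer to the natural module $N$. For $Sp_{2n}$ with $n$ even, write $N=N_1\perp N_2$ with $\dim N_1=\dim N_2$. Let $\iota\in G$ be an involution interchanging $N_1,N_2$ and let $\xi\in Sp(N_1)$ be a transvection.

**Theorem.** *$\mathbf C$ generates $G$ if and only if*
$$\sum_{i=1}^t\bigl(b(E_{g_i})-b_J(E_{g_i})\bigr)<(t-1)u_J\quad\text{for every maximal proper }J\tag{$*$}$$
*and none of the following holds.*

(i) *$t=2$ and $g_1^2,g_2^2$ are central.*

(ii) *$G=SO_{2n+1}$ and $\sum_i\operatorname{rank}(g_i-\epsilon_i)\le2n$ for some signs $\epsilon_i$.*

(iii) *$G=Sp_{2n}$, $t=2$ and $g_1,g_2$ have quadratic minimal polynomials.*

(iv) *$G=Sp_{2n}$, $n$ is even and, up to order and signs, the classes are those of $(\iota,\iota,\xi)$ or of $(\iota,\xi\iota)$.*

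(v) *$G=Sp_{2n}$, $p=2$ and $\sum_i\operatorname{rank}(g_i-1)\le2n$; or $G=Sp_4$, $p=2$ and this inequality holds after applying the exceptional isogeny.*

(vi) *$\sum_i\operatorname{codim}(G/H)^{g_i}\le\dim G/H$, where $H$ is connected of maximal rank and $(G,H)$ is $(F_4,B_4)$ or $(G_2,A_2)$, or $(F_4,C_4)$ with $p=2$, or $(G_2,\tilde A_2)$ or $(G_2,A_1\tilde A_1)$ with $p=3$.*

**0.3.** We record two consequences.

(a) *In types $A,D,E$, if we set aside pairs of involutions modulo the centre, whether $\mathbf C$ generates $G$ depends only on the strata containing the $C_i$, and not on $k$.*

(b) *In any type, $\mathbf C$ generates $G$ if and only if $\sum_i\operatorname{codim}(G/H)^{g_i}>\dim G/H$ for every maximal closed subgroup $H$ of positive dimension.*

The inequalities in (b) are used as a sufficient condition in [Ge], [BGG1]; the question of their necessity arises in [Bu]. Inequalities related to $(*)$ occur in the work of Simpson [Si] on $SL_n$ and of Wright [Wr] on products of classes in compact groups. The triples in 0.2(iv) with $n\ge4$ are missing from the list of exceptions in [BGG2, Theorem 4] (arXiv version). A short direct proof that they do not generate is given in 5.1.

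In §1 we compute fixed point dimensions from strata. In §2 we show that $(*)$ holds exactly when some tuple in $\mathbf C$ lies in no proper parabolic subgroup, and that $C_1\cdots C_t$ is then dense. A general tuple then generates a subgroup of maximal rank, which we determine in §3 and §4. The rank arguments in §3 are in the spirit of Scott [Sc]. In §4 strata are combined with a count of weights of the kind used by Guralnick and Lawther [GL].

**0.4.** *Notation.* We fix a maximal torus $T$ and a Borel subgroup $B\supset T$. Let $R$ be the root system, $\mathcal B$ the variety of Borel subgroups, and $P_J,L_J$ the standard parabolic and Levi subgroups. Thus $\dim G/P_J=u_J$. For a parabolic subgroup $P$, with unipotent radical $U_P$, let $z_P$ be the dimension of the centre of $P/U_P$. Reductive subgroups need not be connected. The empty set has dimension $-\infty$. Cohomology is $l$-adic and homology is its dual. For $x\in G^t$ put $\mathbf m(x)=x_1\cdots x_t$.

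For an operator $h$ on a vector space $M$, let $\rho_M(h)=\operatorname{rank}(h-1)$ and let $\nu_M(h)$ be the codimension of a largest eigenspace. Neither number increases on passing to the graded space of an $h$-stable filtration.

## 1. Fixed points on partial flag manifolds

**1.1.** In §1 and §2 the field $k$ is any algebraically closed field, and classes may be central. In this section $G$ is any connected reductive group. Let $\mathcal B_g$ be the variety of Borel subgroups containing $g$ and let $d_g$ be its dimension. We use two known results.

(a) ([Sp].) *$\mathcal B_g$ has pure dimension, and the class of $g$ has dimension $2(\dim\mathcal B-d_g)$. In particular, $g$ is regular if and only if $d_g=0$.*

(b) ([L1, 2.2] and its proof.) *The image of $H_{2d_g}(\mathcal B_g)\to H_{2d_g}(\mathcal B)$ is an irreducible $W$-module $E_g$ with $b(E_g)=d_g$. Every irreducible constituent $E$ of $H_{2d_g}(\mathcal B_g)$ has $b(E)\ge d_g$.*

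**1.2.** Fix $g$ and $J$, and put $d=d_g$. Identify $\mathcal P_g=(G/P_J)^g$ with the set of conjugates $P$ of $P_J$ containing $g$. The fibre of $\pi:\mathcal B_g\to\mathcal P_g$ at $P$ is the variety of Borel subgroups of $P/U_P$ containing the image of $g$. Let $d(P)$ be its dimension and let $e=\min_Pd(P)$. We claim:

(a) *$\dim\mathcal P_g=d-e$ and $e=b_J(E_g)$.*

Let $X$ be a component of $\mathcal B_g$. Near a general point, $X$ coincides with $\mathcal B_g$. Both $\mathcal B_g$ and the fibres of $\pi$ have pure dimension, so $\dim\pi(X)=d-d(P)$ for general $P\in\pi(X)$. Since $d(P)$ is upper semicontinuous, the first equality follows.

Choose $X$ with $\dim\pi(X)=d-e$. Let $h\in H^2(\mathcal B)$ be the inverse image of a very ample class on $G/P_J$; it is $W_J$-invariant. The class $h^{d-e}\cap[X]$ is represented by a nonzero effective cycle lying in finitely many fibres of $\mathcal B\to G/P_J$. Hence it is a nonzero element of the image of $H_{2e}(P_J/B)$. So $E_g|_{W_J}$ has a constituent in common with $H_{2e}(P_J/B)$. Now $H^{2e}(P_J/B)$ is a quotient of the $e$-th symmetric power of the reflection representation of $W_J$. Therefore $b_J(E_g)\le e$.

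Conversely, let $E'$ be a constituent of $E_g|_{W_J}$. It occurs in $H^{2d}(\mathcal B_g)$. The action of $W_J$ on this space comes from an action on $R\pi_*\mathbf Q_l$, which on the stalk at $P$ is the Springer action for $P/U_P$ (see [BM], [L2]). Let $\mathcal F_j$ be the $E'$-isotypic part of $R^j\pi_*\mathbf Q_l$. By the Leray spectral sequence, $H^{2d-j}(\mathcal P_g,\mathcal F_j)\ne0$ for some $j$. So the set $S$ of points where $\mathcal F_j$ has nonzero stalk has dimension at least $d-j/2$.

On $S$ we have $d(P)\ge j/2$, while the set where $d(P)>j/2$ has dimension less than $d-j/2$. Hence $d(P)=j/2$ for some $P\in S$. Applying 1.1(b) to $P/U_P$ gives $b(E')\ge d(P)\ge e$, and (a) follows.

**1.3.** From 1.1(a) and 1.2(a) we obtain the following three statements. For (b), note that the image in $L_J$ of an element of $P_J$ is a limit of conjugates of that element.

(a) $\operatorname{codim}(G/P_J)^g=u_J-b(E_g)+b_J(E_g)$.

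(b) *The closure of the class $C$ of $g$ contains a class $C'$ of $L_J$ such that $2\operatorname{codim}(G/P_J)^g=\dim C-\dim C'$.*

(c) *If $E_g$ has a nonzero $W_J$-invariant vector, then $g$ is conjugate to an element of $P_J$ whose image in $L_J$ is regular.*

## 2. Irreducible tuples

**2.1.** For a closed subgroup $H$ of $G$ put
$$\delta(H)=\dim G/H+\dim(\mathbf C\cap H^t)-\dim\mathbf C.$$
Computing in two ways the dimension of $\{(g,y)\in C_i\times G/H;\ gy=y\}$, we get
$$\delta(H)=\dim G/H-\sum_i\operatorname{codim}(G/H)^{g_i}.$$
By 1.3(a), condition $(*)$ says that $\delta(P)<0$ for every maximal parabolic subgroup $P$. From the definition:

(a) *The tuples in $\mathbf C$ which are conjugate into $H^t$ form a set of dimension at most $\dim\mathbf C+\delta(H)$.*

A tuple is called *irreducible* if its entries lie in no common proper parabolic subgroup.

**2.2.** Let $\kappa:G^t\to G^t/\!/G$ be the quotient by simultaneous conjugation. Let $H\subset G$ be reductive. For a cocharacter $\lambda$ of $H$, let $P_\lambda$ be the group of all $h\in H$ such that $\lim_{a\to0}\lambda(a)h\lambda(a)^{-1}$ exists. We have $P_\lambda=L_\lambda U_\lambda$, where $L_\lambda$ is the centralizer of $\lambda$ and $U_\lambda$ is the unipotent radical. We use the following facts.

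(a) (Hilbert–Mumford criterion; see [Ri].) Call $x\in H^t$ *stable* if it lies in no $P_\lambda^t$ with $\lambda$ noncentral in $H$. The stable points form an open set. The $H^0$-orbit of a stable point has dimension $\dim H-\dim Z(H)$ and is a full fibre of $H^t\to H^t/\!/H^0$.

(b) ([Vi], [Ma].) The morphism $H^t/\!/H^0\to G^t/\!/G$ is finite.

(c) ([Gu].) A class of $G$ meets $H$ in finitely many $H^0$-classes. The same holds for its closure, which is a finite union of classes.

(d) ([L3, §4].) If $D$ is an $H^0$-class in $H$, $D'$ is an $L_\lambda^0$-class in $L_\lambda$ and $h\in D'$, then $\dim(D\cap hU_\lambda)\le\frac12(\dim D-\dim D')$.

**2.3.** Let $\mathbf D=D_1\times\dots\times D_t$ be a product of $H^0$-classes in a reductive subgroup $H$. We claim:

(a) $\dim\kappa(\mathbf D)\ge\dim\mathbf D-\dim H+\dim Z(H)$.

We use noetherian induction on $H$. If $\mathbf D$ has a stable point, then equality holds by 2.2(a),(b).

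Suppose that it has none. The pairs $(P_\lambda,L_\lambda)$ fall into finitely many $H^0$-orbits. So for one such pair $(P,L)$, with $L\ne H$, the $H^0$-conjugates of $\mathbf D\cap P^t$ are dense in $\mathbf D$. The image of $D_i\cap P$ in $L$ lies in $\overline{D_i}$. By 2.2(c),(d) this image contains an $L^0$-class $D_i'$ with $\dim(D_i\cap P)\le\frac12(\dim D_i+\dim D'_i)$. Putting $\mathbf D'=\prod D'_i$, we get
$$\dim\mathbf D\le\tfrac12(\dim H-\dim L)+\tfrac12(\dim\mathbf D+\dim\mathbf D').$$
Thus $\dim\mathbf D-\dim H\le\dim\mathbf D'-\dim L$. Since $\mathbf D'\subset\overline{\mathbf D}$ and $Z(H)\subset Z(L)$, the induction hypothesis for $L$ gives (a).

**2.4.** Let $G$ be semisimple and suppose that $\mathbf C$ contains an irreducible tuple. By 2.2(a), the irreducible variety $\overline{\kappa(\mathbf C)}$ has dimension $\dim\mathbf C-\dim G$.

(a) *$z_P+2\delta(P)\le0$ for every parabolic subgroup $P$.*

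Let $L$ be a Levi subgroup of $P$. By 1.3(b) there is a product $\mathbf C'\subset\overline{\mathbf C}$ of classes of $L$ with $2\delta(P)=(\dim\mathbf C'-\dim L)-(\dim\mathbf C-\dim G)$. Now apply 2.3(a) to $\mathbf C'$.

(b) *If $H$ is reductive and $\delta(H)\ge0$, then every irreducible tuple in $\mathbf C$ is conjugate into $H^t$.*

By 2.2(c) there is a product $\mathbf D\subset\mathbf C\cap H^t$ of $H^0$-classes with $\dim\mathbf D-\dim H\ge\dim\mathbf C-\dim G$. By 2.3(a), $\kappa(\mathbf D)$ is dense in $\overline{\kappa(\mathbf C)}$. The set $\kappa(H^t)$ is closed by 2.2(b), so it contains $\kappa(\mathbf C)$. We conclude by 2.2(a).

Combining (a) with 2.1(a), we have for any $\mathbf C$:

(c) *$\mathbf C$ contains an irreducible tuple if and only if $(*)$ holds.*

**2.5.** We need the following auxiliary result.

(a) *If $G$ is semisimple and $\mathbf C$ contains an irreducible tuple, then $\mathbf m(\mathbf C)$ is dense in $G$.*

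For $p=0$ one can see this from the differential of $\mathbf m$. To cover all $p$ we count points using principal series representations (compare [L1, 5.3]). For a given root datum and a given $t$, (a) is a first order statement about $k$. So we may assume that $k=\bar{\mathbf F}_p$.

Let $G$ be any connected reductive group and $\mathbf C$ any product of classes. Put
$$Y=\{(x,B')\in\mathbf C\times\mathcal B;\ \mathbf m(x)\in B'\},\qquad\epsilon(\mathbf C)=\dim Y-\dim\mathbf C\ge0.$$
In view of 2.4(a), it suffices to prove:

(b) *$z_G+2\epsilon(\mathbf C)\le\max_P(z_P+2\delta(P))$, where $P$ runs over all parabolic subgroups. The inequality is strict unless $\mathbf m(\mathbf C)$ is dense in a coset of $[G,G]$.*

We use induction on the semisimple rank $r$. Let $\tau:Y\to T$ send $(x,B')$ to the image of $\mathbf m(x)$ in $B'/U_{B'}=T$. Its values lie in one coset of the $r$-dimensional torus $T\cap[G,G]$. Let $Y_1$ be a component of $Y$ of maximal dimension.

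If $\dim\tau(Y_1)=r$, then $\mathbf m(\mathbf C)$ is dense in a coset of $[G,G]$. Moreover $\mathbf m(x)$ is regular semisimple at a general point of $Y_1$, so $\epsilon(\mathbf C)=0$. Hence (b) holds with $P=G$.

Assume now that $\dim\tau(Y_1)<r$. Let $\mathbf F_q$ run through the extensions of a finite field over which all our data are defined and $T$ is split. For a complex character $\theta$ of $T(\mathbf F_q)$ put $f(\theta)=\sum_{y\in Y(\mathbf F_q)}\theta(\tau(y))$. The Lang–Weil estimate, the Cauchy–Schwarz inequality and Parseval's formula give
$$\sum_\theta|f(\theta)|^2\gg q^{2\dim Y+z_G+1}.\tag{c}$$

Let $I_\theta$ be the principal series representation attached to $\theta$. Let $c_i$ be the sum of the elements of $C_i(\mathbf F_q)$ in the group algebra. Then $f(\theta)=\operatorname{tr}(c_1\cdots c_t,I_\theta)$, so $f$ is $W$-invariant. For $P=P_J$, let $Y_P$ be the set of $(x,B')\in Y$ such that all $x_i$ lie in the conjugate of $P$ containing $B'$. We claim:

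(d) *If the stabilizer $W_\theta$ of $\theta$ lies in $W_J$, then $|f(\theta)|\le|Y_P(\mathbf F_q)|$.*

Indeed, $I_\theta$ is induced from the principal series representation $I'$ of $L_J(\mathbf F_q)$, inflated to $P(\mathbf F_q)$. Both have endomorphism algebras of dimension $|W_\theta|$, so every endomorphism of $I_\theta$ is induced from one of $I'$. Hence $c_i$ preserves $I'\subset I_\theta$. Elements outside $P$ carry $I'$ to other summands of the induced module, so $c_i$ acts on $I'$ as the sum of the elements of $(C_i\cap P)(\mathbf F_q)$. Thus
$$f(\theta)=|(G/P)(\mathbf F_q)|\sum_{x\in(\mathbf C\cap P^t)(\mathbf F_q)}\operatorname{tr}(\mathbf m(x),I').$$
This is a sum of $|Y_P(\mathbf F_q)|$ roots of unity, which gives (d).

Let $W'$ be a subgroup of $W$ such that $W_J$ is the smallest parabolic subgroup containing it. The $W'$-invariants in the character lattice of $T$ have rank $z_{P_J}$, so $W'$ fixes $O(q^{z_{P_J}})$ characters $\theta$. By (d),
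$$\sum_\theta|f(\theta)|^2\ll\sum_{P=P_J}q^{z_P+2\dim Y_P}.$$
Comparing with (c), we find a $P$, necessarily proper, with $z_P+2\dim Y_P>z_G+2\dim Y$.

Let $L$ be its Levi subgroup. The image of $\mathbf C\cap P^t\to L^t$ is a finite union of products of classes. For one of them, say $\mathbf C'$, over which the fibres have dimension $a$, we have
$$\dim Y_P=\dim G/P+a+\dim\mathbf C'+\epsilon(\mathbf C').$$
Let $\delta'$ be the analogue of $\delta$ for $L,\mathbf C'$. By induction, $z_P+2\epsilon(\mathbf C')\le z_Q+2\delta'(Q)$ for some parabolic subgroup $Q$ of $L$. The set $\mathbf C\cap(QU_P)^t$ has dimension at least $a+\dim(\mathbf C'\cap Q^t)$. Hence
$$\delta(QU_P)\ge\delta'(Q)-\epsilon(\mathbf C')+\dim Y_P-\dim\mathbf C.$$
It follows that
$$z_Q+2\delta(QU_P)\ge z_P+2(\dim Y_P-\dim\mathbf C)>z_G+2\epsilon(\mathbf C).$$
Thus (b) holds, and with it (a).

## 3. The subgroup generated by a general tuple

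**3.1.** We return to the setting of 0.1, 0.2 and assume $(*)$.

(a) *There is an irreducible $x\in\mathbf C$ with the following properties. The element $\mathbf m(x)$ generates a dense subgroup of $T$. The closure $H$ of $\langle x_1,\dots,x_t\rangle$ is reductive. If $\mathbf D$ is the product of the $H^0$-classes $D_i$ of the $x_i$, then the $G$-conjugates of $\mathbf D$ are dense in $\mathbf C$.*

Only finitely many closed subgroups contain $T$. By 2.2(c) there are therefore finitely many pairs $(H',\mathbf D')$ with $H'\supset T$ reductive and $\mathbf D'\subset\mathbf C\cap H'^t$ a product of $H'^0$-classes. Remove from $\mathbf C$ the reducible tuples and the closures of those sets $G\cdot\mathbf D'$ which are not dense. By 2.4(c) a nonempty open $G$-stable set remains. By 2.5(a) its image under $\mathbf m$ contains a nonempty open subset of $T$.

Our assumption on $k$ implies that the elements generating a dense subgroup of $T$ are dense in $T$. Choose $x$ in the open set so that $\mathbf m(x)$ is such an element. Then $H$ lies in no proper parabolic subgroup, so it is reductive by the Borel–Tits theorem. Thus (a) holds.

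Since $\kappa(\mathbf C)$ dominates $G/\!/G$, we deduce:

(b) $\dim\mathbf D-\dim H\ge\dim\mathbf C-\dim G\ge\operatorname{rk}G$.

In the rest of §3 and in §4 we assume that $H\ne G$, and we prove that one of 0.2(i)–(vi) holds.

**3.2.** Let $R_H$ be the root system of $H^0$ and let $V=\operatorname{Lie}G/\operatorname{Lie}H$. The weights of $V$ are the elements of $R-R_H$, each with multiplicity one.

(a) *For every composition factor $M$ of the $H$-module $V$ we have $\sum_i\rho_M(x_i)=\dim M$.*

The $Z_G(x_i)$-orbit of the base point of $G/H$ is fixed pointwise by $x_i$. Looking at its tangent space we get $\rho_V(x_i)\le\dim C_i-\dim D_i$. So $\sum_i\rho_V(x_i)\le\dim V$ by 3.1(b). On the other hand, $\sum_i(x_i-1)M$ is a nonzero submodule of $M$, so $\sum_i\rho_M(x_i)\ge\dim M$. Adding over all $M$, we see that equality holds throughout.

Let $\Gamma=H/H^0$. We regard it as a subgroup of $W$ preserving a set of positive roots in $R_H$. The images of the $x_i$ generate $\Gamma$ and have product $1$.

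**3.3.** We collect some elementary facts.

(a) *Let $u\in GL(A)$, $v\in GL(A')$, $a=\dim A$, $a'=\dim A'$. Then $\rho(u\otimes v)\ge a'\nu(u)$ and $\rho(u\otimes v)\ge a\nu(v)$. If both are equalities, then $u$ and $v^{-1}$ have the same minimal polynomial, of degree $c$ say, and $\rho(u\otimes v)=aa'(1-1/c)$.*

Let $a_{z,j}$ (resp. $a'_{z,j}$) be the number of Jordan blocks of $u$ (resp. $v^{-1}$) with eigenvalue $z$ and size at least $j$. The fixed space of $u\otimes v$ has dimension $\sum a_{z,j}a'_{z,j}$. We have $\sum a_{z,j}=a$ and $\max a_{z,j}=a-\nu(u)$, and similarly for $v$. This gives the inequalities. If both are equalities, then the two arrays have the same support and are constant on it. The last assertion follows.

(b) *Let $y\in GL(A)$ and let $h$ act on $A\otimes A$ by $u\otimes v\mapsto yv\otimes u$. If $y=1$, then $\rho(h)=\binom a2$. If $y\ne1$, then $\rho(h)\ge\binom a2+a$. If $a\ge3$, $y$ is not scalar and $\rho(y)\ge2$, then $\rho(h)\ge\binom a2+2a-2$.*

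The number $\varphi(y)=a^2-\rho(h)$ is the dimension of the space of bilinear forms $\phi$ with $\phi(u,v)=\phi(yv,u)$. We have $\varphi(1)=\binom{a+1}2$. If $y\ne1$ is scalar, these forms are alternating, so $\varphi(y)\le\binom a2$.

Otherwise choose $u\ne0$ which is not an eigenvector. The functional $\phi(\cdot,u)$ vanishes on $yu-u$. If this functional is zero, then $\phi$ descends to $A/k[y]u$. So $\varphi(y)\le a-1+\varphi(\bar y)$, where $\bar y$ is the operator induced on this quotient. By induction on $a$ we get $\varphi(y)\le a-1+\binom{a-1}2=\binom a2$.

Suppose that $a\ge3$ and $\rho(y)\ge2$. If $\rho(y)=2$, take $u\notin(y-1)A$. Then either $\dim k[y]u\ge3$ or $\bar y\ne1$. In both cases $\varphi(\bar y)\le\binom{a-2}2$, which gives the last bound.

(c) (Ree [Re].) *For a permutation $\sigma$ of $n$ objects, let $\operatorname{ind}\sigma$ be $n$ minus the number of cycles. If $\sigma_1\cdots\sigma_t=1$ and $\langle\sigma_1,\dots,\sigma_t\rangle$ has $o$ orbits, then $\sum_i\operatorname{ind}\sigma_i\ge2(n-o)$.*

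(d) (See [BGG2, §1].) *Two operators with quadratic minimal polynomials cannot act irreducibly on a space of dimension greater than $2$.*

**3.4.** We claim:

(a) *Either 0.2(i) holds, or $H^0$ is semisimple and acts irreducibly on every composition factor $M$ of $V$.*

The restriction of $M$ to $H^0$ is a sum of $n$ pairwise nonisomorphic irreducible modules, permuted transitively by $\Gamma$. If $x_i$ induces the permutation $\sigma_i$, then $\rho_M(x_i)\ge\operatorname{ind}(\sigma_i)\dim M/n$. By 3.2(a) and 3.3(c) we get $2n-2\le n$.

If $n=2$, equality holds. So two of the $x_i$ act on $M$ as involutions interchanging the summands, and the others act trivially. The image of $H^0$ in $GL(M)$ is then commutative and is inverted by these involutions. Hence $M$ has just two weights $\pm\beta$, and $\beta$ is orthogonal to $R_H$.

If $n=1$, the torus $Z(H^0)^0$ acts on $M$ by a $\Gamma$-invariant character. As $x$ is irreducible, $H$ centralizes no nontrivial torus, so this character is trivial. Hence the weights of $M$ lie in $\mathbf QR_H$.

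Thus every root lies in $\mathbf QR_H$ or is orthogonal to it. Since $R$ is irreducible, either $R_H$ has full rank and $n=1$ for all $M$, or $H^0=T$ and $n=2$ for all $M$.

In the second case each $x_i$ sends every root $\beta$ to $\pm\beta$, so it acts on $R$ as $\pm1$. Exactly two of the $x_i$ act as $-1$. Their squares, and the remaining $x_i$, lie in $T$ and are killed by all roots. So 0.2(i) holds.

From now on we assume the second alternative in (a). Note that $\Gamma$ then fixes the highest weight of every $M$.

**3.5.** Let $F$ be the set of simple factors of $H^0$ which act nontrivially on $M$. It is $\Gamma$-stable, and $M=\bigotimes_{f\in F}M_f$ as a module for the simply connected cover of $H^0$.

(a) *$|F|\le2$. If $F$ is not a single $\Gamma$-orbit, then $M$ is a tensor product of two modules of dimension $2$. In that case exactly two of the $x_i$ act nontrivially on $M$, each as $u\otimes v$ with $u,v^{-1}$ nonscalar and conjugate.*

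Suppose that $F$ is not a single orbit. Then $M=A\otimes A'$, where $H$ acts projectively and irreducibly on both factors and both have dimension at least $2$. The $x_i$ have no common eigenvector in $A$, so $\sum_i\nu_A(x_i)\ge\dim A$. The same holds for $A'$. By 3.2(a), both equalities in 3.3(a) hold for every $x_i$, and the degrees $c_i$ satisfy $\sum_i(1-1/c_i)=1$. So two of the $c_i$ equal $2$ and the others equal $1$. Now use 3.3(d).

It remains to exclude the case where $F$ is a single orbit of size $n\ge3$. Let $a=\dim M_f$, and let $\Lambda$ be the set of weights of $M$, so that $|\Lambda|=a^n$. Each $x_i$ normalizes a Borel subgroup of $H^0$, by [St, 7.2]. Filtering $M$ by the heights of its weights, we see that $\rho_M(x_i)$ is at least the index of the permutation of $\Lambda$ given by the image of $x_i$ in $\Gamma$. By 3.2(a) and 3.3(c), $\Gamma$ has at least $a^n/2$ orbits on $\Lambda$. An element $\gamma$ has at most $a^{n-\operatorname{ind}(\gamma|F)}$ fixed points on $\Lambda$. Hence
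$$|\Gamma|^{-1}\sum_{\gamma\in\Gamma}a^{-\operatorname{ind}(\gamma|F)}\ge\tfrac12.$$

The left side decreases strictly with $a$. For $a=2$ it is $2^{-n}$ times the number of $\Gamma$-orbits on subsets of $F$. The subsets of sizes $0,1,n-1,n$ form four orbits, and no other subset is fixed. So this number is at most $2^{n-1}+3-n$. We conclude that $n=3$ and $a=2$.

The highest weight of $M$ is then a root lying in the span of three orthogonal roots and making equal angles with them. The squared cosine of this angle is $1/3$, which cannot occur in a root system. Thus (a) holds.

**3.6.** Suppose that $H^0=SO_{2n}$ and that $G=SO_{2n+1}$, or $G=Sp_{2n}$ with $p=2$. In both cases $V$ is irreducible.

In the first case $H$ stabilizes a nondegenerate line $\ell$, and $V=\ell\otimes\ell^\perp$. If $x_i$ acts on $\ell$ by $\epsilon_i$, then $\rho_V(x_i)=\operatorname{rank}(x_i-\epsilon_i)$. So 0.2(ii) holds. In the second case $V$ is the Frobenius twist of $N$, so 0.2(v) holds.

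This disposes of type $B_2$. Indeed, there $H^0=SO_4$, possibly after applying the exceptional isogeny when $p=2$. From now on $G$ is not of type $B_2$.

**3.7.** Join two simple factors of $H^0$ when they form the set $F$ of some $M$. Each root of $G$ lies in the span of the roots of one factor or of two joined factors. So the resulting graph is connected. By 3.5(a) there are three possibilities:

(I) there are at least two factors, each of type $A_1$ and normalized by $H$;

(II) there are exactly two factors, and $H$ interchanges them;

(III) $H^0$ is almost simple.

In the lists below we use the classification of root subsystems. We also use that $R_H$ is closed in $R$, unless $p=2$ in types $B,C,F$ or $p=3$ in type $G_2$.

Consider (I). Here $\Gamma=1$. By 3.5(a) and connectedness of the graph, all but two of the $x_i$ centralize $H$ and act trivially on every $M$. Such elements are central in $G$, so $t=2$.

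If $G$ has type $G_2$, then $H=A_1\tilde A_1$. For $p\ne3$ the module $V$ is irreducible of dimension $2\cdot4$, contrary to 3.5(a). So $p=3$, and 0.2(vi) holds since $\delta(H)\ge0$.

Otherwise any two joined factors span a subsystem of type $B_2$. It follows that $R_H$ is the set of all roots of one length. Hence $G=Sp_{2n}$ and $H=SL_2^n$. The modules $M$ are the tensor products of two of the natural modules. By 3.5(a), the $n$ components of $x_i$ have the same quadratic minimal polynomial. So 0.2(iii) holds.

**3.8.** Consider (II). Since $F$ is $\Gamma$-stable, no root of $R-R_H$ lies in the span of a single factor. So $R_H$ is the union of two orthogonal, $W$-conjugate, irreducible parabolic subsystems. The possibilities for $(G,H^0)$ are
$$(C_{2m},C_mC_m),\ m\ge2;\qquad(D_{2m},D_mD_m),\ m\ge3;$$
$$(E_8,D_4D_4);\qquad(E_8,A_4A_4);\qquad(F_4,B_2B_2),\ p=2.$$
For $A_4A_4$ the tensor factors of $M$ have dimensions $5$ and $10$, so they cannot be interchanged. In the other cases $M=A\otimes A$ with $a=\dim A\ge4$.

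The number of $x_i$ which interchange the factors is even and positive. Each of them has the form in 3.3(b), for a suitable identification of the factors. Since $4\binom a2>a^2$, there are exactly two; let $y,y'$ be the corresponding operators. Any other $x_i$ acting nontrivially has $\rho_M(x_i)\ge a$, by 3.3(a). Equality requires it to be $u\otimes1$ or $1\otimes u$ with $\rho(u)=1$. The image of $H$ in $PGL(M)$ is not solvable, so it is not topologically generated by two involutions. Since $a^2=2\binom a2+a$, statements 3.2(a) and 3.3(b) leave two cases, up to exchanging $y,y'$:

(a) $y=y'=1$, and exactly one further $x_i$ acts nontrivially, as $u\otimes1$ or $1\otimes u$ with $\rho(u)=1$;

(b) $y=1$, $\rho(y')=1$, and no further $x_i$ acts nontrivially.

For $C_mC_m$ we have $V=N_1\otimes N_2$, on which $\iota$ acts as the flip and only $\pm1$ act trivially. So (a) and (b) are the two cases of 0.2(iv).

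For $D_mD_m$ and $D_4D_4$, each factor acts on $A$ through $SO(A)$, and $a$ is even. The sum of the Dickson invariants of the two components defines a homomorphism $H\to\mathbf Z/2$, trivial on $H^0$. Its value on an element as in 3.3(b) is the class of $y$ in $k^*O(A)/k^*SO(A)$. An element of $k^*O(A)$ with $\rho=1$ is a reflection, so it has nontrivial class. In both (a) and (b) the values on the $x_i$ therefore add up to $1$. This contradicts $\mathbf m(x)\in H^0$.

For $B_2B_2$ there are two modules $M$. The corresponding modules $A$ are the two $4$-dimensional fundamental modules of $B_2$. Applying (a), (b) to both, we find an element of $B_2$ which acts as a transvection on each. It would be both a long and a short root element, which is impossible.

**3.9.** Consider (III). The classical cases are those of 3.6.

In type $G_2$, the group $H^0$ is $A_2$, or $\tilde A_2$ with $p=3$. In type $F_4$, it is $B_4$ or $D_4$, or else $C_4$ or $\tilde D_4$ with $p=2$. In each of these cases, no nontrivial diagram automorphism fixes the highest weights of all the $M$. So $H$ is connected and lies in one of the subgroups $H'$ listed in 0.2(vi). By 3.1(a) and 2.1(a) we have $\delta(H')\ge0$, so 0.2(vi) holds.

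There remain $(E_7,A_7)$, $(E_8,A_8)$ and $(E_8,D_8)$. We now show that these do not occur.

## 4. Three subgroups of $E_7$ and $E_8$

**4.1.** In the three cases we may take $M$ to be $\Lambda^4k^8$, $\Lambda^3k^9$ and a half-spin module, respectively. Put $n=8,9,8$, respectively. Since $\Gamma$ fixes the highest weight of $M$, the group $H$ can be disconnected only in the first case. Until 4.4 we assume that $H$ is connected, and we apply §1 to $H$.

Let $h\in H$. For a partition $\mu$ put $\eta(\mu)=\sum_j(j-1)\mu_j$. We use the standard labels, $b$-invariants and branching rules [GP].

- In type $A$, the module $E_h$ is labelled by a partition $\mu(h)$ of $n$, and $b(E_h)=\eta(\mu(h))$.
- In type $D_8$, it is labelled by a pair $\{\alpha,\beta\}$ of partitions (with a sign if $\alpha=\beta$). We put $\mu(h)=\alpha+\beta$. Then $b(E_h)=2\eta(\mu(h))+\min(|\alpha|,|\beta|)$.

In both types $E_h$ contains the representation $\mu(h)$ of a parabolic subgroup $S_n$. So it has nonzero invariants under the Young subgroup $S_\mu$ whenever $\mu(h)$ dominates $\mu$. By 1.3(c):

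(a) *If $\mu(h)$ dominates $\mu$, then $h$ lies in a parabolic subgroup with Levi factor of type $\prod_jA_{\mu_j-1}$, and its image in that factor is regular.*

Let $n-s(h)$ be the number of parts of $\mu(h)$. Then $s(h)=0$ exactly when $h$ is central in $H$. We claim:

(b) $\sum_is(x_i)\ge n$.

Take $J$ of type $A_{n-2}$ or $D_7$, so that $u_J=n-1$ or $14$. Remove a box from the last row of $\mu(h)$, or from the last row of the longer of $\alpha,\beta$. This gives a constituent of $E_h|_{W_J}$ whose $b$-invariant is smaller by at least $n-s(h)-1$, or $2(7-s(h))$. By 1.3(a), the fixed locus of $h$ on $H/P_J$ has codimension at most $s(h)$, or $2s(h)$. The tuple $x$ is irreducible in $H$. So by 2.4(a) these codimensions add up to more than $u_J$, and (b) follows.

**4.2.** Restricted to the subgroup of type $A_{n-1}$, the module $M$ is a sum of exterior powers. Its weights are indexed by subsets $S\subset\{1,\dots,n\}$ of cardinality $4$, of cardinality $3$, or of a fixed parity, respectively. Divide $\{1,\dots,n\}$ into blocks of sizes $\mu_j$. Let $c(S)$ be the largest size of a block meeting both $S$ and its complement, with $c(S)=1$ if there is no such block.

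(a) *If $\mu(h)$ dominates $\mu$ and all parts of $\mu$ lie in $\{1,2,3,5\}$, then $\rho_M(h)\ge\sum_S(1-1/c(S))$.*

By 4.1(a), $M$ has an $h$-stable filtration such that $h$ acts on each quotient as a scalar times a tensor product of exterior powers of cyclic matrices. By 3.3(a) it suffices to check the following: for $c\in\{2,3,5\}$ and $0<j<c$, a cyclic $y\in GL_c$ has $\nu\ge(1-1/c)\binom cj$ on $\Lambda^jk^c$.

This is clear for $j=1$ and $j=c-1$. By duality, only $c=5$, $j=2$ remains. If $v$ is a cyclic vector, then the vectors $y^jv$ ($-2\le j\le2$) form a basis. So an alternating form $\phi$ which $y$ multiplies by a given scalar is determined by $\phi(v,yv)$ and $\phi(v,y^2v)$. Hence $\nu\ge8$, as required.

A partition with a given number of parts dominates the one whose parts are as equal as possible. For $s(h)=1,2,\dots$ we may therefore take in (a), successively,
$$\mu=21^6,\ 2^21^4,\ 2^31^2,\ 2^4,\ 3^22,\ 3^22,\ 53\qquad(n=8),$$
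$$\mu=21^7,\ 2^21^5,\ 2^31^3,\ 2^41,\ 32^3,\ 3^3,\ 3^3,\ 531\qquad(n=9).$$
Counting subsets gives the following lower bounds for $\rho_M(h)$.

| $H$ | $\dim M$ | $s=1$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|---|
| $A_7$ | 70 | 20 | 28 | 32 | 32 | 46 | 46 | 56 | |
| $A_8$ | 84 | 21 | 32 | 37 | 40 | 52 | 54 | 54 | 66 |
| $D_8$ | 128 | 32 | 48 | 56 | 56 | 82 | 82 | 100 | |

If $n=8$, $s(h)=4$ and $\mu(h)\ne2^4$, we may take $\mu=32^21$. This gives $44$ for $A_7$ and $76$ for $D_8$.

**4.3.** Compare these bounds with 4.1(b) and with $\sum_i\rho_M(x_i)=\dim M$. The only possibility left is that $n=8$, that exactly two of the $x_i$ are noncentral in $H$, and that both have $\mu(x_i)=2^4$.

For $A_7$ these two elements are quadratic on $k^8$, by [L1, 3.2]. This contradicts 3.3(d).

For $D_8$ each of the two classes has dimension $64-2\min(|\alpha|,|\beta|)$, by 1.1. Since $\dim\mathbf D\ge128$ by 3.1(b), both have label $\{2^4,\emptyset\}$. This stratum of $SO_{16}$ is described in [L1, 3.9, 3.10]. If $p=2$, it consists of involutions. If $p\ne2$, it consists of involutions and of elements $\pm u$ with $u$ unipotent.

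For this label, 4.1(a) applies to both classes of Levi subgroups with $\mu=2^4$. We use the class for which the sets $S$ have odd cardinality. Each quotient of the filtration in 4.2 is then a tensor product of one or three modules of dimension $2$, and both kinds occur. So both elements have $\rho_M\ge64$.

If $p\ne2$, the tensor cube of a Jordan block of size $2$ has only three Jordan blocks. So an element with image $\pm u$ would have $\rho_M>64$. Hence both elements are involutions modulo the centre of $H$. Then $H$ is solvable, a contradiction.

**4.4.** Finally let $H$ be disconnected. Then $M=\Lambda^4N$ with $N=k^8$. An element $h\in H-H^0$ induces on $SL(N)$ the inverse adjoint map for a nondegenerate bilinear form $\phi$. Define $y\in SL(N)$ by $\phi(u,v)=\phi(yv,u)$. Then $y$ preserves $\phi$, and $h^2$ acts as conjugation by $y^{\pm1}$.

By [St, 7.2] there is a totally isotropic subspace $U$ of dimension $4$. Any such $U$ is $y$-stable and defines an $h$-stable filtration of $M$ with quotients $\Lambda^jU\otimes\Lambda^{4-j}(N/U)$. On these quotients $h$ interchanges the two tensor factors. By 3.3(b), applied with $a=4,6,4$,
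$$\rho_M(h)\ge6+15+6=27.$$
An element of $H^0$ which is not central in $G$ has $\rho_M\ge20$: it either acts as $-1$ or is covered by 4.2. At least two of the $x_i$ lie outside $H^0$. It follows that $t=2$, that both $x_i$ lie outside $H^0$, and that both have $\rho_M\le43$.

Let $h$ be one of them. If $y|_U$ is not scalar, then it has $\nu\ge2$ on $\Lambda^2U$, and 3.3(b) gives $\rho_M(h)\ge10+25+10>43$. So $y$ is scalar on every such $U$. It is then scalar on $N/U\cong U^*$, so its minimal polynomial has degree at most $2$.

Suppose that $\nu(y)\ge2$. Then there is a vector $u\ne0$ with $\phi(u,u)=0$ which is not an eigenvector. The plane $U_0=\langle u,yu\rangle$ is $y$-stable and totally isotropic. Applying [St, 7.2] to $U_0^\perp/U_0$, we find a subspace $U$ as above containing $U_0$, a contradiction. Thus $\nu(y)\le1$.

Since $H$ is not solvable, $\nu(y)=1$ for at least one of $x_1,x_2$. The eigenvalue $c$ of its $7$-dimensional eigenspace is $\pm1$, and the form $\phi(u,v)-c\phi(v,u)$ has rank one. This form cannot be alternating. So $p\ne2$, $c=-1$, and $-y$ is a transvection.

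Now let $x_i=\sigma u$ be the Jordan decomposition of either element. Then $\sigma$ induces an involution of $SL(N)$ with fixed group $Sp_8$ or $SO_8$. The element $u$ is either $1$ or a transvection in $Sp_8$. The two eigenspaces of $\sigma$ on $M$ have dimensions $43,27$ in the symplectic case and $35,35$ in the orthogonal case. A transvection of $Sp_8$ has $\rho=14$ and $\rho=6$ on the eigenspaces of dimensions $43$ and $27$.

Hence $\rho_M(x_i)\in\{27,35,43,70\}$ if $u=1$, and $\rho_M(x_i)\in\{41,49,70\}$ if $u\ne1$. At least one of the two elements has $u\ne1$. So $\rho_M(x_1)+\rho_M(x_2)\ne70$, contrary to 3.2(a).

## 5. Conclusion of the proof

**5.1.** We check that $\mathbf C$ does not generate $G$ in the cases 0.2(i)–(vi). In (i) the generated group is solvable. In (ii) the $x_i$ have a common eigenvector. Case (iii) follows from 3.3(d), and case (vi) from 2.4(b).

For (iv) it is enough to treat $(\iota,\iota,\xi)$, because a conjugate of $\xi\iota$ is a product of conjugates of $\xi$ and $\iota$. We have $(v,\iota v)=0$ for all $v\in N$. Let $x_1,x_2$ be conjugates of $\iota$, put $y=x_1x_2$, and let $x_3$ be a transvection along $v$. Let $A$ be the span of the vectors $y^jv$ ($j\in\mathbf Z$) and let $A'=x_1A$. Each $x_1y^j$ is conjugate to $x_1$ or to $x_2$, so
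$$(y^iv,x_1y^jv)=(v,x_1y^{i+j}v)=0.$$
Thus $A$ and $A'$ are orthogonal, and $A$ is a nonzero proper subspace. The elements $x_1,x_2$ interchange $A,A'$, and $x_3$ preserves each. So the generated group is not dense.

In (v), a generating tuple would give $N=\bigoplus_i(x_i-1)N$. There is then a quadratic form $Q$, with polarization $(\,,)$, such that $Q((x_i-1)v)=(v,x_iv)$ for all $i$ and $v$. It is invariant under every $x_i$, a contradiction. (This obstruction is in [BGG2].)

**5.2.** A generating tuple is irreducible, so $(*)$ is necessary by 2.4(c). Conversely, assume that $(*)$ holds and that none of 0.2(i)–(vi) holds. By §3 and §4, the group $H$ in 3.1(a) is $G$. Together with 5.1 this establishes Theorem 0.2, and 0.3(a) follows at once.

We prove 0.3(b). A maximal closed subgroup is parabolic or reductive, so the inequalities are necessary by 2.4(a),(b). If they hold, then $(*)$ holds. If the group $H$ in 3.1(a) were proper, it would lie in a maximal closed subgroup $H'$. By 2.1(a) we would have $\delta(H')\ge0$, contrary to assumption.

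## 6. Examples

**6.1.** Let $G$ be of type $G_2$. The noncentral strata consist of classes of dimension $12,10,8,6,6$. The corresponding pairs of numbers $b(E)-b_J(E)$, for the two maximal $J$, are
$$(0,0),\quad(1,1),\quad(2,2),\quad(3,2),\quad(2,3).$$
Since $u_J=5$, condition $(*)$ is equivalent to $\sum_i\dim C_i\ge16$.

**6.2.** Let $G$ be of type $E_8$ with $p\ne2$. By [L1, 3.12], one stratum is the union of a semisimple class $C$ and a unipotent class $C'$, both of dimension $128$. The class $C$ contains the involutions which act on $T$ by inversion. Two general involutions of this kind generate a dense subgroup of $T.2$, which lies in no proper parabolic subgroup. Hence $(*)$ holds for any two classes in this stratum.

It follows that $C\times C'$ and $C'\times C'$ generate $G$, although $C\times C$ does not. These products have dimension $256=\dim G+\operatorname{rk}G$, the least value allowed by 3.1(b).

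## References

[BM] W. Borho and R. MacPherson, *Partial resolutions of nilpotent varieties*, Astérisque 101–102 (1983), 23–74.

[Bu] T. C. Burness, *On the topological generation of exceptional groups by unipotent elements*, arXiv:2206.10150.

[BGG1] T. C. Burness, S. Gerhardt and R. M. Guralnick, *Topological generation of exceptional algebraic groups*, Adv. Math. 369 (2020); arXiv:1909.02752.

[BGG2] T. C. Burness, S. Gerhardt and R. M. Guralnick, *Topological generation of simple algebraic groups*, arXiv:2108.06592.

[GP] M. Geck and G. Pfeiffer, *Characters of finite Coxeter groups and Iwahori–Hecke algebras*, Oxford Univ. Press, 2000.

[Ge] S. Gerhardt, *Topological generation of special linear groups*, arXiv:1801.10065.

[Gu] R. M. Guralnick, *Intersections of conjugacy classes and subgroups of algebraic groups*, Proc. Amer. Math. Soc. 135 (2007), 689–693.

[GL] R. M. Guralnick and R. Lawther, *Generic stabilizers in actions of simple algebraic groups I*, Mem. Amer. Math. Soc. (2024).

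[L1] G. Lusztig, *On conjugacy classes in a reductive group*, in Representations of Reductive Groups, Progr. Math. 312, Birkhäuser, 2015, 333–363.

[L2] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984), 205–272.

[L3] G. Lusztig, *Character sheaves on disconnected groups, I*, Represent. Theory 7 (2003), 374–403.

[Ma] B. Martin, *Reductive subgroups of reductive groups in nonzero characteristic*, J. Algebra 262 (2003), 265–286.

[Re] R. Ree, *A theorem on permutations*, J. Combin. Theory Ser. A 10 (1971), 174–175.

[Ri] R. W. Richardson, *Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups*, Duke Math. J. 57 (1988), 1–35.

[Sc] L. L. Scott, *Matrices and cohomology*, Ann. of Math. 105 (1977), 473–492.

[Si] C. Simpson, *Products of matrices*, Canad. Math. Soc. Conf. Proc. 12 (1992), 157–185.

[Sp] N. Spaltenstein, *Classes unipotentes et sous-groupes de Borel*, Lecture Notes in Math. 946, Springer, 1982.

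[St] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).

[Vi] E. B. Vinberg, *On invariants of a set of matrices*, J. Lie Theory 6 (1996), 249–269.

[Wr] A. Wright, *Sums of adjoint orbits and $L^2$-singular dichotomy for $SU(m)$*, Adv. Math. 227 (2011); arXiv:0910.1856.
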